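\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Spreading speeds and homogenization for monostable monotone systems in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that monostable reaction-diffusion equations in a time-periodic, spatially random medium with finite range of dependence have a deterministic spreading speed in every direction, and that they homogenize almost surely to a geometric front motion. The result holds in every space dimension and requires no KPP condition, isotropy or convexity. It follows from an abstract theorem on random monotone growth processes, together with an approximation of monostable dynamics by strictly pushed dynamics. The same conclusions are obtained for a two species competition reaction-advection-diffusion model with random coefficients, whether or not its speed is linearly determinate.
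\end{abstract}

{\bf Key words:} Monotone systems, random media, spreading speeds, stochastic homogenization, non-KPP reactions, competition models.

\smallskip

{\bf AMS Subject Classification:} 35B27, 35K57, 37C65, 60K35, 92D25

\section{Introduction}

Random media describe habitats whose heterogeneity has a fixed law but no repeating pattern. For periodic habitats, the propagation theory of order-preserving systems is well developed. Weinberger \cite{Wein} obtained directional spreading speeds for monostable recursions, and Liang and Zhao \cite{LiangZhao} treated semiflows. Nadin \cite{Nadin} constructed pulsating fronts in time-space periodic media. Fang, Yu and Zhao \cite{FYZ} established traveling waves and spreading speeds for time-space periodic monotone semiflows and applied them to two competing species. Du, Li and Shen \cite{DLS} extended this theory to several dimensions. The monotone systems approach needs no KPP condition, but it relies on the translation symmetry of the habitat.

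Now consider the equation
\begin{equation}\label{scalar}
u_t=\Delta u+f(t,x,u,\omega),\qquad t>0,\ x\in\R^d,
\end{equation}
where $\omega$ is a stationary random medium. Under the KPP condition $f\le f_u(t,x,0,\omega)u$, propagation is governed by the linearization at zero. This case was studied by G\"artner and Freidlin \cite{GF} for $d=1$, and by Lions and Souganidis \cite{LS}, Zlato\v s \cite{ZlaKPP}, and Zhang and Zlato\v s \cite{ZZKPP} for general $d$.

To describe what one hopes to prove without that condition, let $c^*$ be a positive continuous function on the unit sphere, and put $H(p)=|p|c^*(p/|p|)$, $H(0)=0$. For a nonempty closed set $\Gamma\subset\R^d$, let $\Theta_\Gamma$ be the nonnegative Lipschitz viscosity solution of
\begin{equation}\label{eik}
H(\nabla\Theta)=1\ \text{ in }\R^d\setminus\Gamma,\qquad \Theta=0\ \text{ on }\Gamma .
\end{equation}
It is the arrival time of a front which starts from $\Gamma$ and has speed $c^*(e)$ where its outer normal is $e$. There is at most one such solution, by the comparison principle for the equation $k+H(\nabla k)=1$ satisfied by $k=1-e^{-\Theta}$ (see \cite{BCD}).

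\begin{definition}\label{def}
An equation or system with equilibria $0$ and $1$ homogenizes with spreading speed $c^*$ if $c^*$ is deterministic and the following holds for almost every $\omega$. Let $\Gamma$ be nonempty and closed, $\theta\in(0,1)$, and $\Gamma_R=\{x:\dist(x,R\Gamma)\le1\}$. Let $0\le u^R\le1$ be solutions whose initial data vanish outside $\Gamma_R$ and have first component at least $\theta$ on $\Gamma_R$. Then, locally uniformly in each of the two regions,
\[
\lim_{R\to\infty}u^R(Rt,Rx)=\begin{cases}1,& t>\Theta_\Gamma(x),\\ 0,& 0\le t<\Theta_\Gamma(x).\end{cases}
\]
\end{definition}

For $\Gamma=\{x\cdot e\le0\}$ we have $\Theta_\Gamma=(x\cdot e)_+/c^*(e)$, so $c^*(e)$ is the spreading speed of front-like data in the direction $e$. The choice $\Gamma=\{0\}$ gives the asymptotic shape of solutions with compactly supported data.

Lin and Zlato\v s \cite{LZ} showed that, without the KPP condition, front speeds can be recovered from the asymptotic shape if it has no corners, as in isotropic media. They also observed that corners do occur for ignition reactions, by \cite{CLM}. They left open whether non-KPP equations homogenize in spatially i.i.d.\ media. Such an independence assumption is natural, because ergodicity alone does not suffice for nonconvex Hamilton-Jacobi equations \cite{Zil}. Zhang and Zlato\v s \cite{ZZ} answered the question for ignition reactions with finite range of dependence when $d\le3$, and conditionally for larger $d$. For non-KPP monostable reactions, even the periodic homogenization results of \cite{AG,LZ} concern convex initial sets. General initial sets in periodic media are studied in \cite{GHR} for KPP, ignition and bistable reactions.

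We answer the question for monostable reactions in every dimension. {\it Suppose that $f$ is sufficiently regular, periodic in $t$, stationary with finite range of dependence in $x$, vanishes at $u=0,1$, and satisfies $f\ge\alpha u(1-u)$ for some $\alpha>0$. Then \eqref{scalar} homogenizes with a Lipschitz continuous spreading speed} (Theorem \ref{thm-scalar}). This is a case of our main result, Theorem \ref{main}, on monotone systems of two equations. That theorem also applies to the competition model of \cite{FYZ}, now posed in $\R^d$ with random coefficients:
\begin{equation}\label{VL}
\begin{aligned}
\partial_tU_1&=L_1U_1+U_1(b_1-a_{11}U_1-a_{12}U_2),\\
\partial_tU_2&=L_2U_2+U_2(b_2-a_{21}U_1-a_{22}U_2).
\end{aligned}
\end{equation}
Here $L_i=\operatorname{tr}(D_i\nabla^2)-g_i\cdot\nabla$, and all coefficients depend on $(t,x,\omega)$. The speed of \eqref{VL} need not be linearly determinate even for constant coefficients \cite{HH}.

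The difficulty is that a monostable front may be pushed by its bulk or pulled by its tail. The first possibility prevents a reduction to a linear equation. The second lets the front feel the medium far ahead of it, which obstructs the martingale argument used for ignition reactions. We proceed in four steps: (1) prove homogenization for any monotone growth process which, up to a small relative error, can be restarted from its invaded set; (2) show that a small increase of the growth rate changes all arrival times by a factor close to one; (3) switch this increase off at very small densities, so that the front becomes strictly faster than its linearization; (4) show that such a strictly pushed front can be restarted.

The martingale in step (1) goes back to Kesten \cite{Kes} and was developed in \cite{ACS,AC,ZZ}. We also use block arguments from percolation theory \cite{GK} and fractional moments as in \cite{AM}. Step (2) trades errors for time shifts, following Fife and McLeod \cite{FM}. A gap between the linear and nonlinear speeds appears as a hypothesis in \cite{ZlaGen}; here it is created by approximation.

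Section 2 contains the abstract theory. In section 3 we carry out steps (2)--(4) and treat \eqref{scalar} and \eqref{VL}.

\section{Random monotone growth processes}

This section formulates three assumptions on arrival times and deduces from them the existence of spreading speeds.

\subsection{Preliminaries}

We write $B_\rho(x)$ for the closed Euclidean ball, $K_z=z+[0,1)^d$ for $z\in\Z^d$, and $[x]=z$ for $x\in K_z$. For $A\subset\Z^d$, let $A^\rho=\{z\in\Z^d:\dist(z,A)\le\rho\}$. The letters $c,C$ denote positive deterministic constants which may change from line to line.

Let $(\Omega,\mc F,\PP)$ carry a measure-preserving group $\{\sigma_z\}_{z\in\Z^d}$. The medium in $U\subset\R^d$ is a $\sigma$-algebra $\mc F(U)$, increasing in $U$ and compatible with the shifts. The $\mc F(U)$ with $U$ bounded generate $\mc F$. We assume a {\it finite range of dependence}: there is $\ell$ such that $\mc F(U)$ and $\mc F(U')$ are independent whenever $\dist(U,U')>\ell$. In particular, each $\sigma_z$ with $z\ne0$ is ergodic.

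We will use the following estimate several times. Let $O_i$, $i\in\Z^d$, be events of probability at most $p$, such that families indexed by sets at distance greater than an integer $k$ are independent. Split a set $I$ of at most $n$ indices into its classes modulo $k+1$. H\"older's inequality gives
\begin{equation}\label{dep}
\EE\exp\Big(\lambda\sum_{i\in I}1_{O_i}\Big)\le\big(1+pe^{(k+1)^d\lambda}\big)^n,\qquad\lambda\ge0 .
\end{equation}
Hence, for given $\eps,L,k$ and sufficiently small $p$, more than $\eps n$ of these events occur with probability at most $e^{-Ln}$.

A {\it growth process} is a family of random variables $T_A(x)\in\{0,1,2,\dots\}$, indexed by $x\in\Z^d$ and nonempty $A\subset\Z^d$. We regard $T_A(x)$ as the time at which an invasion started from $A$ reaches $x$, and we put $G_t(A)=\{x:T_A(x)\le t\}$ for integers $t\ge0$. We assume the following for some constant $M\ge1$.

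\begin{enumerate}
\item[(A1)] {\sc (Stationarity and invasion)} $T_{A+z}(x+z,\omega)=T_A(x,\sigma_z\omega)$, $G_0(A)=A$, and $|T_A(x)-T_A(y)|\le M|x-y|$.

\item[(A2)] {\sc (Locality)} For every large integer $r$ there is a stationary, order-preserving random map $\Phi_r$ on the subsets of $\Z^d$, with $\Phi_r(\emptyset)=\emptyset$ and
\[
G_{r-\lceil M\rceil}(A)\subset\Phi_r(A),\qquad \Phi_r(G_t(A))\subset G_{t+r}(A).
\]
The event $\{x\in\Phi_r(A)\}$ belongs to $\mc F(B_{Mr}(x))$ and depends on $A$ only through $A\cap B_{Mr}(x)$.

\item[(A3)] {\sc (Restart)} For each $\eps\in(0,1)$, outside an event whose probability is $O(r^{-k})$ for every $k$, the implication
\[
T_A(0)\le t+(1-\eps)r\ \Longrightarrow\ 0\in\Phi_r(G_t(A))
\]
holds for all $A$ and $t$.
\end{enumerate}

We may take $M$ to be an integer. From (A1) and (A2) we obtain, for large $r$,
\begin{equation}\label{growth}
A^{r/(2M)}\subset\Phi_r(A)\subset A^{Mr},\qquad \Phi_r^n(A)\subset G_{nr}(A),
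\end{equation}
and
\begin{equation}\label{speed}
M^{-1}\dist(x,A)-C\le T_A(x)\le M\dist(x,A).
\end{equation}

\subsection{Concentration of arrival times}

For large $r$, let $N_A=\min\{n\ge0:0\in\Phi_r^n(A)\}$.

\begin{lemma}\label{mart}
Assume (A1) and (A2). There is $C$, independent of $r$ and $A$, such that with $n_*=1+\dist(0,A)/r$ we have $N_A\le Cn_*$ and
\[
\PP(|N_A-\EE N_A|\ge\lambda)\le2\exp\big(-\lambda^2/(Cn_*)\big),\qquad\lambda>0.
\]
\end{lemma}

\begin{proof}
By \eqref{growth} and monotonicity, $N_A\le Cn_*$ and
\begin{equation}\label{nbhd}
N_B-C\le N_{B'}\le N_B\quad\text{whenever }B\subset B'\subset B^{4Mr}.
\end{equation}
By locality we may replace $A$ by its intersection with a large ball. The sets $A_n=\Phi_r^n(A)$ are then finite and increasing. Let $\mc G_n$ be generated by $A_1,\dots,A_n$.

An atom of $\mc G_n$ on which $A_n=B$ depends only on the medium within distance $2Mr$ of $B$. Let $B'=B^{4Mr}$. The iterates of $B'$ are determined by the update rules at sites outside $B'$. Hence $N_{B'}$ depends only on the medium at distance at least $3Mr$ from $B$, and it is independent of the atom once $Mr>\ell$.

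Put $m(B)=\EE N_B$. Since $N_A=\min\{N_A,n\}+N_{A_n}$, it follows from \eqref{nbhd} that
\[
\big|\EE[N_A\mid\mc G_n]-\min\{N_A,n\}-m(A_n)\big|\le C .
\]
Moreover $|m(A_{n+1})-m(A_n)|\le C$, by \eqref{growth} and \eqref{nbhd}. The martingale $\EE[N_A\mid\mc G_n]$ therefore has bounded increments, and it equals $N_A$ after $Cn_*$ steps. Azuma's inequality gives the result.
\end{proof}

For a unit vector $e$ and $s>0$, define
\[
\Pi_s(e)=\{z\in\Z^d:z\cdot e\le-s\},\qquad X_e(s)=T_{\Pi_s(e)}(0).
\]

\begin{lemma}\label{conc}
Assume (A1)--(A3). For all $\eps>0$ and $k$,
\[
\PP\big(|X_e(s)-\EE X_e(s)|\ge\eps s\big)=O(s^{-k})\quad\text{as }s\to\infty.
\]
\end{lemma}

\begin{proof}
Let $A=\Pi_s(e)$, $r=\lceil\sqrt s\rceil$ and $r'=\lfloor(1-\eps)r\rfloor$. Let $n_1\le Cs/r$ be a deterministic bound for $N_A$. Outside an event of probability $O(s^{-k})$, the implication in (A3) holds at every site of $B_{n_1Mr}(0)$. Locality and induction on $n\le n_1$ then show that
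\[
|x|\le(n_1-n)Mr,\quad T_A(x)\le nr'\quad\Longrightarrow\quad x\in\Phi_r^n(A).
\]
Together with \eqref{growth}, this gives $r'(N_A-1)\le X_e(s)\le rN_A$. By Lemma \ref{mart}, we have $|X_e(s)-r\EE N_A|\le C\eps s$ outside an event of probability $O(s^{-k})$. Since $X_e(s)\le Cs$, also $|\EE X_e(s)-r\EE N_A|\le C\eps s$ for large $s$. As $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Spreading speeds}

The error in Lemma \ref{conc} is only $o(s)$, which is too large for an approximate subadditivity argument. We show instead that a speed achieved with high probability at one scale is nearly achieved at all much larger scales.

\begin{proposition}\label{planar}
Assume (A1)--(A3). The limit $\mu(e)=\lim_{s\to\infty}\EE X_e(s)/s$ exists, lies in $[1/M,M]$, and is Lipschitz continuous in $e$.
\end{proposition}

\begin{proof}
Let $\mu$ be the lower limit. It lies in $[1/M,M]$ by \eqref{speed}. Fix $\eps\in(0,1/2)$, choose a large $s$ with $\EE X_e(s)\le(\mu+\eps)s$, and put $r=\lceil(\mu+3\eps)s\rceil$. Call a site $x$ good if $x\in\Phi_r(x+\Pi_s(e))$, and bad otherwise. Partition $\Z^d$ into blocks of side $r$, and call a block bad if it contains a bad site. By (A2) and Lemma \ref{conc}, the probability that a given block is bad tends to zero as $s\to\infty$. Measured in blocks, the range of dependence of these events is bounded independently of $s$.

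Suppose that $0\notin\Phi_r^n(\Pi_{s'}(e))$. We construct sites $x_j\notin\Phi_r^{n-j}(\Pi_{s'}(e))$, $0\le j\le n$, with $x_0=0$ and $|x_{j+1}-x_j|\le Mr$. If $x_j$ is good, then locality and monotonicity allow us to choose $x_{j+1}$ with $(x_{j+1}-x_j)\cdot e\le-s$. If $x_j$ is bad, then \eqref{growth} allows us to choose it with $(x_{j+1}-x_j)\cdot e\le-r/(4M)$.

Every step lowers $x_j\cdot e$ by at least $cr$, so the path visits each block at most $C$ times. There are at most $C^n$ possible sequences of blocks. These constants do not depend on $s$. By \eqref{dep}, if $s$ is large, then with probability at least $1-e^{-n}$ every such path has at most $\eps n$ bad sites among $x_0,\dots,x_{n-1}$. On this event, $x_n\notin\Pi_{s'}(e)$ forces $(1-\eps)ns<s'$.

Taking $n=\lceil s'/((1-\eps)s)\rceil$, we conclude that $X_e(s')\le nr$ with probability at least $1-e^{-n}$. Thus
\[
\limsup_{s'\to\infty}\frac{\EE X_e(s')}{s'}\le\frac{\mu+4\eps}{1-\eps},
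\]
and the limit exists.

For the continuity, let $r=X_e(s)+M\le Cs$, so that $0\in\Phi_r(\Pi_s(e))$. For $e'$ near $e$ and $s'=(1-C|e-e'|)s$, we have $\Pi_s(e)\cap B_{Mr}(0)\subset\Pi_{s'}(e')$. By (A2),
\begin{equation}\label{lip}
X_{e'}\big((1-C|e-e'|)s\big)\le X_e(s)+M .
\end{equation}
This gives $|\mu(e)-\mu(e')|\le C|e-e'|$.
\end{proof}

\begin{theorem}\label{abstract}
Assume (A1)--(A3), and let $c^*=1/\mu$. For almost every $\omega$ the following holds. If $\Gamma$ is nonempty and closed, and $R^{-1}\dist(Rx,A_R)\to\dist(x,\Gamma)$ for all $x$, then
\[
\lim_{R\to\infty}R^{-1}T_{A_R}([Rx])=\Theta_\Gamma(x)\quad\text{locally uniformly in }\R^d .
\]
\end{theorem}

\begin{proof}
By the Borel-Cantelli lemma, the following two statements hold almost surely, for all rational $\eps\in(0,1)$ and all $e$ in a countable dense set. First, for large integers $s$,
\[
|T_{x+\Pi_s(e)}(x)-\mu(e)s|\le\eps s\quad\text{for all sites }|x|\le s^2 .
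\]
Second, for large $r$, the implication in (A3) holds at all sites $|x|\le r^2$. Fix such an $\omega$.

By (A1) and \eqref{speed}, every sequence $R\to\infty$ has a subsequence along which the rescaled arrival times converge locally uniformly. The limit $h$ is Lipschitz, vanishes on $\Gamma$, and is positive elsewhere. Let $x_0\notin\Gamma$. We claim that for all $e$ and all small $\varrho>0$ there are $z^\pm\in B_{C\varrho}(x_0)$ with
\begin{align}
(z^+-x_0)\cdot e&\le-\varrho,& h(z^+)&\ge h(x_0)-\mu(e)\varrho,\label{plus}\\
(z^--x_0)\cdot e&\ge-\varrho,& h(z^-)&\le h(x_0)-\mu(e)\varrho.\label{minus}
\end{align}
By compactness and the continuity of $\mu$, it suffices to treat $e$ in the dense set. Write $A=A_R$, $x=[Rx_0]$, $s=\lfloor\varrho R\rfloor$ and $\Pi=x+\Pi_s(e)$.

For $r=\lceil(\mu(e)+2\eps)s\rceil$ we have $x\in\Phi_r(\Pi)$. Let $t$ be the maximum of $T_A$ on $\Pi\cap B_{Mr}(x)$. Then $x\in\Phi_r(G_t(A))$, so $T_A(x)\le t+r$. Letting $R\to\infty$ and then $\eps\to0$ gives \eqref{plus}.

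For $r=\lfloor(\mu(e)-2\eps)s\rfloor$ we have $x\notin\Phi_r(\Pi)$. Let $t=T_A(x)-\lfloor(1-\eps)r\rfloor$, which is nonnegative if $\varrho$ is small. By (A3), $x\in\Phi_r(G_t(A))$. Hence $G_t(A)\cap B_{Mr}(x)$ is not contained in $\Pi$. This gives \eqref{minus}.

Suppose a smooth function with gradient $p=|p|e$ at $x_0$ touches $h$ there from above. Letting $\varrho\to0$ in \eqref{plus}, we get $|p|\le\mu(e)$. If it touches from below, \eqref{minus} gives $|p|\ge\mu(e)$. Thus $h$ solves \eqref{eik}, and uniqueness completes the proof.
\end{proof}

\section{Monostable systems and the competition model}

We now consider the system
\begin{equation}\label{sys}
\partial_tu_i=L_iu_i+F_i(t,x,u,\omega),\qquad L_i=\operatorname{tr}(D_i\nabla^2)-g_i\cdot\nabla,\qquad i=1,2,
\end{equation}
for $u=(u_1,u_2)\in[0,1]^2$. Vectors are ordered componentwise, numbers are identified with constant vectors, and $|u|=\max_i|u_i|$. We write $\partial_j$ for $\partial/\partial u_j$ and $u\wedge1$ for the componentwise minimum.

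\subsection{Assumptions and arrival times}

All constants in the following assumptions are uniform in $(t,x,\omega)$.

\begin{enumerate}
\item[(H1)] The coefficients are $\Z^d$-stationary and $1$-periodic in $t$. The matrices $D_i$ are symmetric and uniformly positive definite. The functions $D_i,g_i,F,F_u$ are bounded and H\"older continuous in $(t,x)$, and $F_u$ is Lipschitz in $u$. Moreover $\partial_jF_i\ge0$ for $i\ne j$, $F$ vanishes at $u=0$ and $u=1$, and $F_1=0$ when $u_1=0$.

\item[(H2)] $D_i(t,x)$ is $\mc F(B_1(x))$-measurable. For every large $\rho$ there are $g_i^\rho$ and $F^\rho$ which satisfy (H1) uniformly in $\rho$, whose values at $x$ are $\mc F(B_\rho(x))$-measurable, and for which
\[
|g_i-g_i^\rho|+|F-F^\rho|+|F_u-F_u^\rho|\le Ce^{-c\rho}.
\]

\item[(H3)] For each $\delta\in(0,1)$ there is $\tau$ such that every solution with $u_1(s,\cdot)\ge\delta$ on $B_\delta(y)$ satisfies $u(t,\cdot)\ge1-\delta$ on $B_{1/\delta}(y)$ for all $t\ge s+\tau$.

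\item[(H4)] Let $\zeta=\partial_1F_1(t,x,0)$. The solution of $w_t=L_1w+\zeta w$ with $w(s,\cdot)=1_{B_1(y)}$ satisfies $w(s+t,y)\to\infty$ as $t\to\infty$, uniformly in $(s,y,\omega)$. There are $\alpha>0$ and $q\in(0,\infty)^2$ such that
\[
\partial_1F_2(t,x,0)\ge\alpha,\qquad\partial_2F_2(t,x,0)\le-\alpha,\qquad F_u(t,x,1)q\le-\alpha .
\]

\item[(H5)] For each $\delta>0$ there is $\delta'\in(0,\delta)$ with the following property. If $0\le z\le1$ is a lower solution of $z_t=L_2z+F_2(t,x,\delta',z)$ in $(0,s]\times B_{1/\delta'}(y)$ which vanishes there at time $0$, then $z(s,y)<\delta$.
\end{enumerate}

Condition (H2) is automatic if the coefficients themselves have finite range of dependence. The extra generality is needed for \eqref{VL}. Condition (H3) is monostability, and (H4) is nondegeneracy of the two equilibria. Condition (H5) prevents $u_2$ from forming a separate front ahead of $u_1$.

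We use the comparison principle, interior estimates and the parabolic Harnack inequality without further comment (see \cite{Lie}). The last of these applies to $u_1$, since $|F_1|\le Cu_1$. Put
\[
\psi(t,x)=e^{C_*t}\sum_{j=1}^d(e^{x_j}+e^{-x_j}),
\]
where $C_*\ge1$ is so large that $(\partial_t-L_i)\psi/\psi$ exceeds the Lipschitz constant of $F$ in $u$. Note that $\psi>e^{|x|/\sqrt d}$ for $t\ge0$.

Given a solution $u$ and $x\in\Z^d$, let $u^{\rm loc}$ solve the system with coefficients $g_i^\rho,F^\rho$ in $B_\rho(x)$, with the same initial data and zero boundary values. Since $|\nabla u|\le C(1+t^{-1/2})$, comparison gives
\[
|u-u^{\rm loc}|(t,y)\le Ce^{Ct}\big(e^{-c\rho}+e^{-\rho/\sqrt d}\psi(t,y-x)\big).
\]
Thus for each $k$ there is $C_k$ such that, for large $n$ and $\rho=C_kn$,
\begin{equation}\label{loc}
|u-u^{\rm loc}|\le e^{-kn}\quad\text{on }[0,n]\times B_{kn}(x).
\end{equation}
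The function $u^{\rm loc}$ depends only on the data and the medium in $B_{2\rho}(x)$. The same estimate holds for the linear equation \eqref{lin} below, with data in $[0,1]$.

For nonempty $A\subset\Z^d$, let $u_A$ be the solution with initial value $1/2$ on $\bigcup_{z\in A}K_z$ and $0$ elsewhere. We take a multiple of the period as the unit of time. By (H3), we may then assume that $u_{\{0\}}(1,\cdot)\ge1/2$ on $K_z$ for $|z|\le1$. Consequently
\begin{equation}\label{mono}
u_A(t+1,x)\ge u_A(t,x).
\end{equation}
For $x\in\R^d$, define
\[
T_A(x)=\min\{n\in\{0,1,\dots\}:u_A(n,\cdot)\ge1/2\text{ on }K_{[x]}\}.
\]
By comparison, $T_A(x)\le T_A(y)+T_{\{y\}}(x)$ for $x,y\in\Z^d$, and (A1) holds.

\begin{lemma}\label{width}
Let $v=u_A$. For $\delta\in(0,1)$ and $S>0$ there are $\tau_\delta,c_S>0$, independent of $A$ and $\omega$, such that:
\begin{enumerate}
\item[(i)] $v(t,x)\ge1-\delta$ if $t\ge T_A(x)+\tau_\delta$;
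\item[(ii)] $T_A(x)\le t+\tau_\delta$ if $|v(t,x)|\ge\delta$;
\item[(iii)] $v_1(t,x)\ge c_S$ if $t\ge\max\{2,T_A(x)-S\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) follows from (H3). If $|v(t,x)|\ge\delta$, then (H5) yields $s\le t$ and $y\in B_{1/\delta'}(x)$ with $v_1(s,y)\ge\min\{\delta',1/2\}$. By \eqref{mono} and the Harnack inequality, $v_1(s+2,\cdot)\ge c$ on $B_1(y)$. Now (H3) gives (ii).

For (iii), we have $v_1(t+S',x)\ge1/2$ with $S'=S+\tau_{1/2}$. If $v_1(t-1,\cdot)\le m$ on $B_\rho(x)$, then comparison gives $v_1(t+S',x)\le Ce^{CS'}(m+e^{-\rho/\sqrt d})$. So for suitable $\rho,m>0$ depending on $S$, the function $v_1(t-1,\cdot)$ exceeds $m$ somewhere in $B_\rho(x)$. The Harnack inequality gives (iii).
\end{proof}

Define $\Phi_r(A)$ to be the set of $x\in\Z^d$ for which $u_A^{\rm loc}(r,\cdot)\ge1/2$ on $K_x$, where the localization is centered at $x$, with $k=1$ and $n=r$ in \eqref{loc}. If the coefficients are not exactly local, we need a margin in this definition, so from now on we replace the threshold $1/2$ in it by $2/3$. By \eqref{loc}, $x\in\Phi_r(A)$ implies $u_A(r,\cdot)\ge1/2$ on $K_x$. Conversely, Lemma \ref{width}(i) and \eqref{loc} give $G_{r-M}(A)\subset\Phi_r(A)$ for large $M$. Since $u_A(t,\cdot)\ge u_{G_t(A)}(0,\cdot)$, assumption (A2) holds. It remains to deal with (A3).

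\subsection{An accelerated upper solution}

Fix a nonempty $B\subset\Z^d$ and write $v=u_B$. By mollification, choose a smooth $\hat T$ such that $\hat T-T_B$, $\nabla\hat T$ and $\nabla^2\hat T$ are bounded. Put
\[
s=s(t,x)=t-\hat T(x).
\]
All constants in this subsection are independent of $B$ and $\omega$.

\begin{lemma}\label{incr}
There are an integer $\tau$ and constants $\beta>0$, $c_0\in(0,1)$ such that, for $t\ge2$, the increment $J(t,x)=v(t+\tau,x)-v(t,x)$ satisfies
\[
J\ge c_0v_1\quad\text{where }s\le0,\qquad J\ge c_0e^{-\beta s}\quad\text{where }s\ge-1 .
\]
\end{lemma}

\begin{proof}
Let $t\ge1$ and $m=v_1(t,x)$. Then $v_1\ge cm$ on $[t+1,t+2]\times B_1(x)$. By (H4), there is an integer $\tau_0$ such that the solution of $w_t=L_1w+\zeta w$ starting from $cm1_{B_1(x)}$ at time $t+1$ is at least $3m$ at $(t+\tau_0,x)$. Until that time it is bounded by $Cm$. Since $F_1(v)\ge\zeta v_1-Cv_1^2$, we obtain $v_1(t+\tau_0,x)\ge3m-Cm^2$.

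Put $J^0=v(\cdot+\tau_0,\cdot)-v\ge0$. For small $\delta_0$, we have shown that $J_1^0\ge v_1$ wherever $t\ge1$ and $v_1\le\delta_0$. We also require $\partial_1F_2\ge\alpha/2$ on $[0,\delta_0]^2$.

By Lemma \ref{width}(ii), there is $S_0\ge1$ such that $s(t,x)\le-S_0$ implies $|v|\le\delta_0$ on $[t,t+\tau_0+2]\times B_1(x)$. In that case $J_1^0(t,x)\ge m$, and
\[
(\partial_t-L_2+C)J_2^0\ge\tfrac\alpha2J_1^0\ge cm\quad\text{on }[t+1,t+2]\times B_1(x),
\]
so that $J_2^0(t+2,x)\ge cm$. For $\tau\ge\tau_0+2$, \eqref{mono} now gives $J\ge cv_1$ where $s\le-S_0$.

Next let $s(t,x)\ge-S_0$, and put $t'=\hat T(x)-S_0-\|\nabla\hat T\|_\infty$. If $t'\ge2$, then $J(t',\cdot)\ge c$ on $B_1(x)$, by the previous step and Lemma \ref{width}(iii). If $t'<2$, then $T_B\le C$ on $B_1(x)$, so $J(0,\cdot)\ge1/4$ there for large $\tau$. In this case we reset $t'=0$. In both cases $0\le t-t'\le s+C$.

Since the system is cooperative, $(\partial_t-L_i+C)J_i\ge0$. For large $\beta$, comparison with $ce^{-\beta(t-t')}(1-|\cdot-x|^2)_+^3$ gives $J(t,x)\ge ce^{-\beta s}$. This also proves the first bound in the remaining range $-S_0\le s\le0$.
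\end{proof}

\begin{proposition}\label{upper}
Let $\lambda,\delta\in(0,1/4]$. There are $\eta,C_0>0$ and, for every $B$ and $\omega$, a function $W:[0,\infty)\times\R^d\to[0,\infty)^2$ with the following properties. It is of class $C^{1,2}$ except at a discrete set of times, where it is left continuous and jumps upward. Moreover:
\begin{enumerate}
\item[(i)] $W(t,x)\ge1$ whenever $[x]\in B$.
\item[(ii)] If $|W(t,x)|\ge\delta$, then $T_B(x)\le(1+\lambda)t+C_0$, $W_1(t,x)\ge\eta$, and $W(t',x)\ge1$ for all $t'\ge t+C_0$.
\item[(iii)] The residuals $\mc R_i=(\partial_t-L_i)W_i-F_i(W\wedge1)$ satisfy $\mc R_1\ge\eta W_1$ where $W_1<1$, and $\mc R_2\ge\eta$ where $W_2<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\xi=\xi(s)$ be smooth and nondecreasing, equal to $0$ for $s\le-1$ and to $1$ for $s\ge0$. For $t\ge2$, define
\[
E_1=(1-\xi)v_1+\xi e^{-\beta s},\qquad E_2=(1-\xi)J_2+\xi e^{-\beta s},\qquad\bar q=(\xi q_1,q_2).
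\]
By Lemmas \ref{width} and \ref{incr}, the vector $E$ is bounded, has a positive lower bound on each set $\{|s|\le S\}$, and satisfies
\begin{equation}\label{E}
c_0E\le J,\qquad E_1\le CE_2,\qquad v_1E_2\le E_1,\qquad(\partial_t-L_i)E_i\ge-CE_i .
\end{equation}
The last inequality holds separately for $v_1$, $J_2$ and $e^{-\beta s}$. On $\{-1\le s\le0\}$, the terms produced by $\xi$ are bounded while $E\ge c$.

Let $N=\tau/\lambda$, and let $t_*\ge2$ be an integer. For $t\in(jN,(j+1)N]$, $j=0,1,\dots$, put
\[
\varrho(t)=c_0e^{C_1(t-(j+1)N)},\qquad V=v+\varrho(t)E,\qquad W=V+\eps\bar q .
\]
Here and in the rest of the proof, $v,J,E,\bar q$ and $s$ are evaluated at the shifted time $t+t_*+j\tau$. We set $W(0,\cdot)=W(0+,\cdot)$. The constants $C_1$, $\eps$ and $t_*$ will be chosen in this order.

By \eqref{E}, $v\le V\le v+J\le1$. Since $\bar q$ is nondecreasing in time, all jumps are upward. By (H1), $\partial_2F_1\le Cu_1$. Therefore \eqref{E} gives $F_i(V)-F_i(v)\le C\varrho E_i$ for $i=1,2$. For large $C_1$ it follows that
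\[
(\partial_t-L_i)V_i-F_i(V)\ge\varrho E_i\ge\varrho_0E_i,\qquad\varrho_0=c_0e^{-C_1N}.
\]
Let $(c_{ik})$ be the mean of $F_u$ on the segment from $V$ to $W\wedge1$. Its off-diagonal entries are nonnegative. Hence, where $W_i<1$,
\[
\mc R_i\ge\varrho_0E_i+\eps(\partial_t-L_i)\bar q_i-\eps\sum_kc_{ik}\bar q_k .
\]
Take $S$ large and then $\eps$ small, with $\eps|q|\le\delta/2$. There are three regions.
\begin{itemize}
\item If $s\ge S$, the segment is close to $1$ and $\bar q=q$. By (H4), $\mc R_i\ge\eps\alpha/2$.
\item If $|s|\le S$, then $\mc R_i\ge c\varrho_0-C\eps\ge\eps$.
\item If $s\le-S$, the segment is close to $0$, $\bar q=(0,q_2)$ and $W_1\le2v_1$. Thus $\mc R_2\ge\eps\alpha q_2/2$ and $\mc R_1\ge\varrho_0v_1-C\eps W_1\ge\eps W_1$.
\end{itemize}
This proves (iii).

By Lemma \ref{width}(i), $W\ge1$ wherever $s$ exceeds a constant depending on $\eps$. So (i) holds for large $t_*$. Finally, if $|W(t,x)|\ge\delta$, then $|v+J|\ge\delta/2$, and Lemma \ref{width}(ii) gives $s\ge-C$. Now (ii) follows from $j\tau\le\lambda t$, Lemma \ref{width}(iii), and the fact that $s$ increases with $t$ at least at unit rate.
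\end{proof}

\subsection{The linearized equation}

Fix $b\in(0,1/5]$, and let $S(t,t')$ be the solution operator of
\begin{equation}\label{lin}
w_t=L_1w+(\zeta+b)w .
\end{equation}
For integers $n\ge1$ and $y,z\in\Z^d$, put $Z_n(y,z)=\inf_{K_z}S(n,0)1_{K_y}$. By periodicity,
\begin{equation}\label{super}
Z_{n+n'}(y,z)\ge Z_n(y,x)Z_{n'}(x,z).
\end{equation}
Harnack chains and exponential upper solutions give
\begin{equation}\label{gauss}
e^{-Cn-C|z-y|^2/n}\le Z_n(y,z)\le e^{Cn-|z-y|^2/(Cn)} .
\end{equation}
The Harnack inequality also gives, for integers $k$ and $t\ge k+1$,
\begin{equation}\label{harn}
\sup_{K_z}S(t,k)1_{K_y}\le CZ_{\lfloor t\rfloor+2-k}(y,z).
\end{equation}

For $v\in\mathbb Q^d$, the limit $\gamma(v)=\lim n^{-1}\log Z_n(0,nv)$, taken along those $n$ with $nv\in\Z^d$, exists almost surely and in $L^1$ and is deterministic. For $v\ne0$ this is Kingman's subadditive ergodic theorem \cite{King}. For $v=0$, the limit equals the supremum over $n$ by \eqref{super}, and it is shift invariant by \eqref{super} and \eqref{gauss}.

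The same two estimates show that $\gamma$ extends to a finite concave function on $\R^d$, with $\gamma(v)\le C-|v|^2/C$. By (H4), there is $n_0$ such that $Z_{n_0}(y,y)\ge2$ for all $y$ and $\omega$. In particular $\gamma(0)>0$. Closing a path from $y$ to $z$ into a loop, we obtain the almost sure bound
\begin{equation}\label{loop}
Z_n(y,z)\le Ce^{n\gamma(0)+C|z-y|}\quad\text{for all }n,y,z .
\end{equation}
Let $\Lambda(p)=\sup_v(\gamma(v)+p\cdot v)$.

\begin{lemma}\label{moment}
For $p\in\R^d$ and $\eps\in(0,1)$, the random variable
\[
Y=\sup_{n\ge1,\ z\in\Z^d}Z_n(0,z)\,e^{p\cdot z-(\Lambda(p)+\eps)n}
\]
satisfies $\EE Y^\vartheta<\infty$ for some $\vartheta>0$.
\end{lemma}

\begin{proof}
Constants may depend on $p$ and $\eps$, but not on the large integer $N$. On bounded functions, consider the positive operator
\[
P=e^{-(\Lambda(p)+\eps)N}\,e^{p\cdot x}\,S(N,0)\,e^{-p\cdot x}.
\]
Let $Q_i=NK_i$ and $P_{ji}=1_{Q_j}P1_{Q_i}$. From \eqref{gauss}--\eqref{loop} and $\gamma(0)\le\Lambda(p)$, we have
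\begin{equation}\label{crude}
\|P_{ji}\|\le e^{N(C-|i-j|^2/C)},\qquad\sum_{k\ge0}\|1_{Q_i}P^k1_{Q_i}\|\le e^{CN}.
\end{equation}

We first show that, for fixed $i$ and $j$, $\|P_{ji}\|\le e^{-\eps N/2}$ with probability tending to one. Fix a large integer $k$, and put $h=\lceil(N+2)/k\rceil$ and $n=(k+2)h$. For sites $y\in Q_i$ and $z\in Q_j$, let $y',z'$ be nearest points of $h\Z^d$. By \eqref{super} and \eqref{gauss},
\[
Z_{N+2}(y,z)\le e^{Ch}Z_n(y',z').
\]
The number of pairs $(y',z')$ is bounded, and the velocities $(z'-y')/n$ belong to a fixed finite set. So with probability tending to one, all these pairs satisfy
\[
\log Z_n(y',z')\le n\Lambda(p)-p\cdot(z'-y')+N/k .
\]
By \eqref{harn}, we then have $\|P_{ji}\|\le CN^de^{-\eps N+CN/k}$, which proves the assertion.

Combining this with \eqref{crude} and \eqref{loc}, we can declare each block $Q_i$ good or bad in such a way that:
\begin{itemize}
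\item the choice depends only on the medium in $B_{CN}(Ni)$;
\item the probability of being bad tends to zero as $N\to\infty$;
\item for all $j$, $\|P_{ji}\|\le e^{-cN(1+|i-j|)}$ if $Q_i$ is good, and $\|P_{ji}\|\le e^{CN-cN(1+|i-j|)}$ if it is bad.
\end{itemize}

Expand $P^k1_{Q_0}$ as a sum over sequences of blocks. We reduce each sequence as follows: whenever it enters a bad block, we skip to its last visit to that block. The reduced path $\pi=(j_0,\dots,j_l)$ starts at $0$ and meets each bad block at most once. By positivity and \eqref{crude}, the sum over the loops erased at one bad block contributes a factor at most $e^{CN}$. Hence
\[
Y':=\sum_{k\ge0}\|P^k1_{Q_0}\|\le\sum_\pi e^{-cN|\pi|+CN\,{\rm bad}(\pi)} .
\]
The sum runs over all finite paths from $0$, $|\pi|=\sum_{i<l}(1+|j_{i+1}-j_i|)$, and ${\rm bad}(\pi)$ is the number of distinct bad blocks on $\pi$.

Choose $L$ with $\sum_je^{-cL(1+|j|)}\le1/4$. By \eqref{dep}, we may fix $N\ge L$ so large that $\EE e^{CL\,{\rm bad}(\pi)}\le2^{l+1}$ for all $\pi$. With $\vartheta=L/N\le1$, we obtain
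\[
\EE (Y')^\vartheta\le\sum_\pi e^{-cL|\pi|}\,\EE e^{CL\,{\rm bad}(\pi)}\le\sum_{l\ge0}4^{-l}2^{l+1}<\infty .
\]
For this fixed $N$, \eqref{super} and \eqref{gauss} bound $Y$ by a constant multiple of $Y'$.
\end{proof}

\begin{definition}
System \eqref{sys} is strictly pushed if there are $b\in(0,1/5]$ and $a,c,C>0$ such that, for all $x,y\in\Z^d$, with probability at least $1-Ce^{-c|x-y|}$,
\begin{equation}\label{pushed}
Z_n(y,x)\le e^{-a|x-y|}\quad\text{for all }1\le n\le T_{\{y\}}(x)+a|x-y| .
\end{equation}
\end{definition}

In words, the solution of the linear equation is still exponentially small when the nonlinear front arrives. We now produce this situation by a small modification of $F$.

For $\kappa>0$, choose a smooth $h_\kappa\ge0$ on $[0,1]$ which vanishes near $0$ and satisfies $0\le h_\kappa'\le1$ and $z-\kappa\le h_\kappa(z)\le z$. Define
\begin{equation}\label{mod}
\tilde F_1=F_1+5b(1-u_1)h_\kappa(u_1),\qquad\tilde F_2=F_2 .
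\end{equation}
The modified system satisfies (H1)--(H5), with the same $\zeta$ and the same unit of time. Indeed, $\tilde F\ge F$, the Jacobian at $0$ is unchanged, and the Jacobian at $1$ only acquires a nonpositive diagonal term. We denote its arrival times by $\tilde T_A$.

\begin{proposition}\label{push}
For every $b\in(0,1/5]$, the modified system is strictly pushed if $\kappa$ is sufficiently small.
\end{proposition}

\begin{proof}
The set $\mc W=\{\gamma\ge-2b\}$ is compact and convex, with $0$ in its interior. Let $\nu$ be its Minkowski functional. The compact set $\{\gamma\ge-b\}$ lies in the interior of $\mc W$, so $\nu\le1/(1+3\eps)$ on it for some $\eps>0$.

{\it Step 1: the linear equation.} If $\gamma(v)\le-b$, concavity provides $p$ with $p\cdot v-\Lambda(p)=-\gamma(v)\ge b$. Use compactness for bounded $v$, and the signed coordinate vectors for large $v$. This gives $a\in(0,1)$ and finitely many $p_j$ such that
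\[
\max_j\big(p_j\cdot v-\Lambda(p_j)\big)\ge2a(1+|v|)\quad\text{whenever }\gamma(v)\le-b .
\]
Let $Y_j$ be the variable of Lemma \ref{moment} for the parameters $p_j$ and $a$. If $n\le(1+2\eps)\nu(z)$, then $\gamma(z/n)<-b$, and so $Z_n(0,z)\le e^{-2a|z|}\max_jY_j$. By Markov's inequality, with probability at least $1-Ce^{-c|z|}$,
\begin{equation}\label{slow}
Z_n(0,z)\le e^{-a|z|}\quad\text{for all }1\le n\le(1+2\eps)\nu(z).
\end{equation}

{\it Step 2: the nonlinear equation.} Let $\eps'>0$ be small. Choose finitely many nonzero rational vectors $v$ with $\gamma(v)>-3b$, such that every point of $\partial\mc W$ is within $\eps'$ of one of them. Let $n$ be large, with all $nv\in\Z^d$. By \eqref{super}, \eqref{gauss} and $Z_{n_0}(y,y)\ge2$, there is an integer $C_2$, independent of $n$ and $\eps'$, such that
\[
Z_{C_2n}(y,y+nv)\ge2\quad\text{for all $y$ and $\omega$}.
\]
By the definition of $\gamma$ and \eqref{loc}, there are events $O_{y,v}\in\mc F(B_{Cn}(y))$ on which
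\[
e^{3bn}Z_n(y,y+nv)\ge2,
\]
and whose probability tends to one as $n\to\infty$. By \eqref{dep}, we may fix $n$ so that, for each $v$ and $k$, at most $\eps'k$ of the events $O_{jnv,v}$, $0\le j<k$, fail, except with probability $e^{-k}$.

Choose $\delta\in(0,1/2)$, independent of $\kappa$, such that $\tilde F_1\ge(\zeta+4b)u_1-\kappa$ for $u_1\le\delta$. Choose $m>0$ such that $w=me^{3bt}S(t,0)1_{K_y}\le\delta$ for $t\le C_2n$. On this time interval, $((w-\kappa e^{Ct})_+,0)$ is a lower solution of the modified system. Finally, take $\kappa$ so small that $\kappa e^{CC_2n}\le m$.

Suppose now that a solution has $u_1\ge m$ on $K_y$ at an integer time. Then $u_1\ge m$ on $K_{y+nv}$ after a further time $n$ if $O_{y,v}$ occurs, and after a further time $C_2n$ in any case. Iterating and using (H3), we get
\[
\tilde T_{\{0\}}(knv)\le(1+C_2\eps')kn+C
\]
with probability at least $1-e^{-k}$.

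Given $z\neq0$, choose $v$ within $\eps'$ of $z/\nu(z)$, and let $k=\lfloor\nu(z)/n\rfloor$. The Lipschitz constant of $\tilde T_{\{0\}}$ on $\Z^d$ does not depend on $\kappa$. Hence, if $\eps'$ was chosen small enough, $\tilde T_{\{0\}}(z)\le(1+\eps)\nu(z)$ with probability at least $1-Ce^{-c|z|}$.

Decrease $a$ so that $a|z|\le\eps\nu(z)$. Then \eqref{slow} and stationarity give \eqref{pushed} for $\tilde T$.
\end{proof}

\subsection{Spreading speeds and homogenization}

\begin{lemma}\label{restart}
If \eqref{sys} satisfies (H1)--(H5) and is strictly pushed, then its arrival times satisfy (A3).
\end{lemma}

\begin{proof}
Fix $\eps\in(0,1)$. Let $\mc B$ be the ball of radius $\sqrt d(C_*+1)r$ about $0$. We work on the event that \eqref{pushed} holds for all sites $x,y$ with $K_x\cap\mc B\ne\emptyset$ and $|x-y|\ge\sqrt r$. Its complement has probability $O(r^{-k})$ for every $k$. All estimates below are uniform on this event, and $r$ is large.

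Suppose that $T_A(0)\le t_0+(1-\eps)r$, and let $B=G_{t_0}(A)$. By (A2), it suffices to show that $T_B(0)\le r-M$. Put $t_1=t_0-\lceil\eps r/4\rceil$. If $t_1\le0$, the bound follows from $T_B\le T_A$. It is trivial if $0\in B$. So we assume that $t_1\ge1$ and $T_A(0)>t_0$.

Write $u(t,x)=u_A(t_1+t,x)$, and let $w$ solve \eqref{lin} with $w(0,\cdot)=u_1(0,\cdot)$. Choose $\delta\le1/4$ such that $\partial_1F_1\le\zeta+b$ on $[0,2\delta]^2$.

{\it Step 1: the old tail is negligible.} We claim that, for each fixed $C_3$,
\begin{equation}\label{tail}
w(t,x)=o(1)\quad\text{if }x\in\mc B,\quad T_A(x)>t_0,\quad t_1+t\le T_A(x)+C_3,
\end{equation}
as $r\to\infty$. We have $F_1(u_A)\le(\zeta+b)(u_A)_1+C1_{\{|u_A|\ge\delta\}}$, and $1_{K_y}\le CS(t',\lfloor t'\rfloor-1)1_{K_y}$ for all $t'$. Duhamel's formula on $[0,t_1]$, Lemma \ref{width}(ii) and \eqref{harn} therefore give
\[
w(t,x)\le C\sum_{y\in\Z^d}\ \sum_{T_A(y)-C\le k<t_1}Z_{\lfloor t_1+t\rfloor+2-k}(y,[x]).
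\]
For each $y$ that contributes, $T_A(x)-T_A(y)\ge\eps r/4-C$, and hence $|[x]-y|\ge\sqrt r$. The time index is at most
\[
T_A(x)-T_A(y)+C+C_3\le T_{\{y\}}(x)+a|[x]-y|,
\]
and at most $C|[x]-y|$ values of $k$ occur. By \eqref{pushed}, $w(t,x)\le C\sum_{|z|\ge\sqrt r}|z|e^{-a|z|}$. This proves \eqref{tail}.

{\it Step 2: comparison.} Let $W$ be given by Proposition \ref{upper} for $B$, $\delta$ and $\lambda=\eps/4$. Put $\Psi=e^{-(C_*+1)r}\psi$. We claim that both components of
\begin{equation}\label{cmp}
W+(w,0)+\Psi-u
\end{equation}
are positive on $[0,r]\times\mc B$. This holds on $\partial\mc B$, where $\Psi>1$. At $t=0$ it is clear for the first component. For the second, either $[x]\in B$ and $W\ge1$, or $T_A(x)-t_1\ge\eps r/4$. In the latter case $u_2(0,x)=o(1)$ by Lemma \ref{width}(ii), while $W_2$ has a positive lower bound by its construction.

Suppose the claim fails. Since $W$ is left continuous and jumps upward, there is a first time $t>0$ at which some component $i$ of \eqref{cmp} vanishes, at an interior point $x$. There $W_i<1$ and $\Psi\le1$. In particular $[x]\notin B$, that is, $T_A(x)>t_0$.

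Let $t_x=T_A(x)-t_1$. If $t>t_x+C_0+3$, then $\Psi(t_x,x)\le e^{-3}$, and $w(t_x,x)=o(1)$ by \eqref{tail}. Since $u_1(t_x,x)\ge1/2$, the claim at time $t_x$ gives $W_1(t_x,x)\ge1/4$. Proposition \ref{upper}(ii) then gives $W(t,x)\ge1$, which is false. Hence $t\le t_x+C_0+3$, and $w(t,x)=o(1)$ by \eqref{tail}.

Apply $\partial_t-L_i$ to the $i$-th component of \eqref{cmp} at the contact point, taking the time derivative from the left. The result is nonpositive. By cooperativity, $F_i(u)\le F_i((W+(w,0)+\Psi)\wedge1)$ there. The choice of $C_*$ now gives
\[
\mc R_i+(\zeta+b)w\,1_{\{i=1\}}<F_i\big((W+(w,0))\wedge1\big)-F_i(W\wedge1).
\]
If $i=1$ and $|W|<\delta$, the right side is at most $(\zeta+b)w$, which contradicts $\mc R_1\ge0$. In all other cases, Proposition \ref{upper} gives $\mc R_i\ge\min\{\eta,\eta^2\}$, while the remaining terms are $O(w)=o(1)$. This is again a contradiction, and the claim is proved.

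{\it Step 3: conclusion.} Let $t^*=T_A(0)-t_1\le(1-3\eps/4)r+1$. At $(t^*,0)$ we have $u_1\ge1/2$ and $w+\Psi=o(1)$. Thus $W_1(t^*,0)\ge1/4$, and
\[
T_B(0)\le(1+\eps/4)t^*+C_0\le r-M .\qedhere
\]
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $d\ge1$, and assume that (H1)--(H5) hold. Then system \eqref{sys} homogenizes in the sense of Definition \ref{def}, with a positive Lipschitz continuous spreading speed $c^*$.
\end{theorem}

\begin{proof}
Let $\lambda\in(0,1/4]$ run through a sequence tending to zero. Take $\eta$ from Proposition \ref{upper} with $\delta=1/4$. Choose $b$ with $5b\le\min\{\eta,1\}$, and then choose $\kappa$ as in Proposition \ref{push}.

By Proposition \ref{upper}(i) and (iii), $W\wedge1$ is an upper solution of the modified system \eqref{mod}, and it lies above $u_B(0,\cdot)$ initially. By part (ii) of that proposition and $\tilde F\ge F$,
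\begin{equation}\label{sandwich}
\tilde T_B\le T_B\le(1+\lambda)\tilde T_B+C_0\quad\text{for all $B$ and $\omega$}.
\end{equation}

By Lemma \ref{restart}, Theorem \ref{abstract} applies to $\tilde T$. Denote the corresponding speed by $c_\lambda^*$ and the limits by $\Theta_\Gamma^\lambda$. We fix an $\omega$ for which its conclusion holds for every $\lambda$ in the sequence. Applying \eqref{sandwich} to half-spaces gives $c_{\lambda'}^*\le(1+\lambda')c_\lambda^*$ for all $\lambda,\lambda'$. Hence $c_\lambda^*$ converges uniformly to a positive continuous function $c^*$.

Given $\Gamma$, let $A_R=\{z:K_z\cap\Gamma_R\ne\emptyset\}$. By \eqref{sandwich}, every subsequential limit $h$ of $R^{-1}T_{A_R}(R\,\cdot)$ satisfies
\[
\Theta_\Gamma^\lambda\le h\le(1+\lambda)\Theta_\Gamma^\lambda .
\]
By the stability of viscosity solutions, $h$ solves \eqref{eik}. Thus $R^{-1}T_{A_R}(R\,\cdot)\to\Theta_\Gamma$ locally uniformly. In the same way $X_e(s)/s\to1/c^*(e)$. Since \eqref{lip} uses only (A1) and (A2), $c^*$ is Lipschitz continuous.

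Finally, let $u^R$ be as in Definition \ref{def}. By (H3), $u^R(n,\cdot)\ge u_{A_R}(0,\cdot)$ for an integer $n$ depending only on $\theta$. Lemma \ref{width}(i) then gives the convergence to $1$ where $t>\Theta_\Gamma(x)$.

On the other hand, $u^R\le W$, where $W$ is constructed for $B=A_R$ and arbitrary $\lambda,\delta$. So $|u^R(Rt,Rx)|<\delta$ whenever $T_{A_R}(Rx)>(1+\lambda)Rt+C_0$. This gives the convergence to $0$ where $t<\Theta_\Gamma(x)$.
\end{proof}

\subsection{Two examples}

In both examples the given coefficients are $1$-periodic in $t$, $\Z^d$-stationary with finite range of dependence, and as regular as in (H1). The $D_i$ are uniformly positive definite, and $\mc F(U)$ is generated by the values of the coefficients for $x\in U$.

We will use the function $\varphi=\varsigma^3$, where $\varsigma(x)=(1-|x-y|^2/\rho_0^2)_+$. If $|g_i|\le1/\rho_0$, then
\begin{equation}\label{bump}
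L_i\varphi\ge\rho_0^{-2}\big(c\varsigma(1-\varsigma)-C\varsigma^2\big)\ge-C\rho_0^{-2}\varphi,
\end{equation}
where the constants depend only on $d$ and the ellipticity bounds.

\begin{theorem}\label{thm-scalar}
Suppose that $f$ vanishes at $u=0,1$ and that $f\ge\alpha u(1-u)$ for some $\alpha>0$. There is $g_0>0$, depending only on $\alpha$, $d$ and the ellipticity bounds, such that the equation
\[
u_t=L_1u+f(t,x,u,\omega)
\]
homogenizes with a positive Lipschitz continuous spreading speed whenever $|g_1|\le g_0$. In particular, this holds for \eqref{scalar} in every dimension.
\end{theorem}

\begin{proof}
Put $u_1=u$ and add the equation $\partial_tu_2=\Delta u_2+u_1-u_2$. Then (H1) and (H2) hold, and the three inequalities in (H4) hold with $q=(1,2)$, after decreasing $\alpha$ if necessary.

Take $\rho_0$ large and $g_0=1/\rho_0$. By \eqref{bump}, $me^{\alpha t/4}\varphi$ is a lower solution of the linearized equation, which gives the rest of (H4). Likewise, $\min\{me^{\alpha t/4},1/2\}\varphi$ is a lower solution of the nonlinear equation. Hence, under the hypothesis of (H3), $u_1\ge1/2$ on any prescribed ball about $y$ after a uniform time.

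If (H3) failed, translation and compactness would give an entire solution $u\not\equiv1$ of a limiting system, with $u_1\ge1/2$. Let $m_i=\inf u_i$. For each $i$, after a further passage to the limit, $m_i$ is attained, and $F_i\le0$ at that point. This gives $m_1=1$ and $m_2\ge m_1$, a contradiction.

For (H5), we have $F_2(\delta',z)\le C\delta'-cz$. Under this inequality,
\begin{equation}\label{barrier}
C'\delta'+e^{-k\rho/\sqrt d}\sum_j2\cosh\big(k(x_j-y_j)\big)
\end{equation}
is an upper solution in $B_\rho(y)$ for small fixed $k>0$ and large $C'$. It exceeds $1$ on the boundary, and it is small at $y$ when $\rho=1/\delta'$ is large. Theorem \ref{main} now applies.
\end{proof}

For the competition model \eqref{VL}, assume that $b_i$ and $a_{ij}$ lie between positive constants. Put $k_i^-=\inf b_i/a_{ii}$ and $k_i^+=\sup b_i/a_{ii}$. Monotone iteration of the period map from $k_i^+$ gives a stationary, time-periodic solution $u_i^*\in[k_i^-,k_i^+]$ of
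\begin{equation}\label{logistic}
\partial_tU=L_iU+U(b_i-a_{ii}U).
\end{equation}
We assume that the first species is the stronger competitor, in the sense that
\begin{equation}\label{strong}
k_0:=\frac{k_2^+}{k_1^-}\max\Big\{\sup\frac{a_{12}}{a_{11}},\ \sup\frac{a_{22}}{a_{21}}\Big\}<1 .
\end{equation}
For constant coefficients, this is exactly the usual strong-weak competition condition.

\begin{theorem}\label{thm-comp}
Assume \eqref{strong}. There is $g_0>0$, depending only on $d$, $k_0$ and the bounds for $D_i,b_i,a_{ij}$, with the following property. If $|g_1|,|g_2|\le g_0$, then \eqref{VL} has a single deterministic spreading speed $c^*$, which is positive and Lipschitz continuous.

More precisely, the following holds almost surely for all nonempty closed $\Gamma$ and all $\theta\in(0,1)$. Suppose that initially $0\le U_i^R\le u_i^*$, $U^R=(0,u_2^*)$ outside $\Gamma_R$, and $U_1^R\ge\theta u_1^*$ on $\Gamma_R$. Then, locally uniformly as $R\to\infty$,
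\[
\begin{aligned}
\big(U^R-(u_1^*,0)\big)(Rt,Rx)&\to0&&\text{where }t>\Theta_\Gamma(x),\\
\big(U^R-(0,u_2^*)\big)(Rt,Rx)&\to0&&\text{where }0\le t<\Theta_\Gamma(x).
\end{aligned}
\]
\end{theorem}

\begin{proof}
The variables $u_1=U_1/u_1^*$ and $u_2=1-U_2/u_2^*$ solve \eqref{sys}, with $g_i$ replaced by $g_i-2D_i\nabla u_i^*/u_i^*$ and
\begin{align*}
F_1&=u_1\big(a_{11}u_1^*(1-u_1)-a_{12}u_2^*(1-u_2)\big),\\
F_2&=(1-u_2)\big(a_{21}u_1^*u_1-a_{22}u_2^*u_2\big).
\end{align*}
Thus (H1) holds. By \eqref{strong},
\[
a_{12}u_2^*\le k_0a_{11}u_1^*,\qquad a_{22}u_2^*\le k_0a_{21}u_1^* .
\]
This gives the three inequalities in (H4), with $q=(1,1)$.

To verify (H2), let $u_i^z\in[k_i^-,k_i^+]$ be the time-periodic solution of \eqref{logistic} in $B_{\rho/2}(z)$ with boundary value $k_i^+$, obtained by the same iteration. In $B_{\rho/2-1}(z)$, the bounded function $u_i^*/u_i^z-1$ solves a linear equation with bounded drift and zero-order coefficient $-a_{ii}u_i^*\le-c$. A barrier of the form \eqref{barrier} with $\delta'=0$, followed by interior estimates, gives
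\[
|u_i^*-u_i^z|+|\nabla u_i^*-\nabla u_i^z|\le Ce^{-c\rho}\quad\text{on }B_{2\sqrt d}(z).
\]
Glue the $u_i^z$ by a smooth $\Z^d$-periodic partition of unity, and substitute the result for $u_i^*$ in the drifts and in $F$. This gives the required $g_i^\rho$ and $F^\rho$.

By \eqref{strong}, there is $\alpha_1\in(0,k_2^-)$ such that
\[
\begin{aligned}
b_1-a_{11}U_1-a_{12}U_2&\ge\alpha_1&&\text{for }U_1\le\alpha_1,\ U_2\le k_2^+,\\
b_2-a_{21}U_1-a_{22}U_2&\ge\alpha_1&&\text{for }U_1,U_2\le\alpha_1 .
\end{aligned}
\]
Choose $\rho_0$ and $g_0=1/\rho_0$ so that $L_i\varphi\ge-\alpha_1\varphi/2$ for the original operators. As in the preceding proof, the lower solutions $me^{\alpha_1t/2}\varphi$ give the instability in (H4). They also reduce (H3) to showing that every entire solution of a limiting system with $m_1=\inf u_1>0$ equals $1$.

Let $m_2=\inf u_2$. Evaluating the equations at the two infima gives
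\[
1-m_1\le k_0(1-m_2),\qquad\text{and}\qquad m_2=1\ \text{ or }\ m_1\le k_0m_2 .
\]
The last alternative would imply $1\le k_0$. Hence $m_1=m_2=1$, and (H3) holds.

Finally, let $z$ be as in (H5), with $\delta'$ small. Then $u_2^*(1-z)$ is an upper solution of the second equation of \eqref{VL} with $U_1=\delta'u_1^*$. It therefore stays above every translate of $\alpha_1\varphi$ supported in $B_{1/\delta'}(y)$. So $1-z\ge c$ on $B_{1/\delta'-\rho_0}(y)$, and $F_2(\delta',z)\le C\delta'-cz$ there. The barrier \eqref{barrier} gives (H5). The result follows from Theorem \ref{main}.
\end{proof}

\begin{remark}
The nondegeneracy in (H4) is used in Lemma \ref{incr} and Propositions \ref{upper} and \ref{push}. Our results do not cover degenerate monostable reactions, or ignition reactions in dimensions $d\ge4$. They also give no rate of convergence, since $\kappa$ in \eqref{mod} is chosen through an ergodic theorem.
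\end{remark}

\end{document}
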